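\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\shB}{\mathcal{B}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\shN}{\mathcal{N}}
\newcommand{\shS}{\mathcal{S}}
\newcommand{\fom}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
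\newcommand{\et}{\mathrm{et}}

\begin{document}

\title{Tight closure, plus closure and curves which do not move}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13A35, 14G17, 14J26}

\begin{abstract}
In every prime characteristic we construct splinters which are not weakly
$F$-regular: in dimension three over $\FF_p(t)$, and in dimension four over
$\FF_p$. We also show that tight closure and plus closure differ for a
homogeneous primary ideal in a three-dimensional normal graded domain over a
finite field. For standard graded rings over an algebraically closed field we
determine all dimensions and ground fields for which such examples exist.
\end{abstract}

\maketitle

%===========================================================
\section*{Introduction}

This paper separates tight closure from plus closure by means of curves of
self intersection zero on projective surfaces. The method works in every
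characteristic $p>0$ and it works over finite fields. It also produces rings in
which all ideals are plus closed but not all ideals are tightly closed.

Let $I$ be an ideal in a Noetherian domain $R$ of characteristic $p$. An element
$a$ lies in the tight closure $I^*$ if there is $c\neq 0$ with
$ca^q\in I^{[q]}$ for all large $q=p^e$. It lies in the plus closure $I^+$ if
$a\in IS$ for some finite extension domain $S$ of $R$. One always has
$I^+\subseteq I^*$.

Here is the construction in outline. Let $D$ be a connected curve on a smooth
projective surface $X$, such that $\O_X(D)$ has degree zero on every component
of $D$. An \'etale $\ZZ/p$-cover of $D$ defines a class in $H^1(D,\O_D)$, and
hence a class $\eta\in H^2(X,\O_X(-D))$. Since $D$ is not big, $\eta$ gives a
tight closure relation in the cone over $X$. If this relation holds in a finite
extension of the cone, then the \'etale cover splits over a finite cover of
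$X$. If moreover no multiple of $D$ moves, this essentially forces the \'etale
cover to extend to a Zariski neighbourhood of $D$, and that can be excluded in
examples. When $D$ is anticanonical, $\eta$ generates the socle of the injective
hull of the residue field, and its survival means that the cone is a splinter.

We apply this to two problems.

The first is Hochster's question whether $I^*=I^+$. Smith \cite{smith} proved
this for parameter ideals. Brenner \cite{bundles} translated the question for
homogeneous primary ideals into the geometry of projective bundles. He obtained
equality when the forcing divisor is semiample \cite[Lemma 4.2]{bundles}, and
degree bounds for the tight closure and the plus closure of three elements in
dimension two \cite[Theorems 10.3 and 10.7]{bundles}. Later he proved $I^*=I^+$
for all homogeneous primary ideals in two-dimensional standard graded domains
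over $\Fbar$ \cite{dimtwo}. Brenner and Monsky \cite{brennermonsky} found a
counterexample over a transcendental extension of $\FF_2$, and they left open
whether equality holds for algebras of finite type over a finite field. We show
that it fails, for every $p$, for a homogeneous primary ideal in a
three-dimensional normal standard graded domain over a finite field
(Theorem \ref{finitefield}).

The second problem is whether the two closures at least single out the same
rings. A domain $R$ is a \emph{splinter} if it is a direct summand of every
finite extension; then $I^+=I$ for all $I$. It is \emph{weakly $F$-regular} if
$I^*=I$ for all $I$. Weakly $F$-regular rings are splinters, and the converse
has long been conjectured for excellent rings. It was proved for Gorenstein
rings by Hochster and Huneke \cite{hhsplitting}, for $\QQ$-Gorenstein rings by
Singh \cite{singh}, and for $F$-finite rings with finitely generated
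anticanonical algebra by Chiecchio, Enescu, Miller and Schwede \cite{cems}. We
disprove the conjecture. Let $t$ be transcendental over $\FF_p$ and blow up
$\PP^2$ in the nine points
$$(0:1:t^j),\quad (t^j:0:1),\quad (1:t^j:0),\qquad j=1,2,3.$$
The cone over this surface is a splinter and is not weakly $F$-regular
(Theorem \ref{ninepoints}). Letting $t$ vary gives a four-dimensional example
over $\FF_p$ (Theorem \ref{family}).

For standard graded rings these results are best possible. Let $k$ be
algebraically closed of characteristic $p$ and let $d\geq2$. We prove in
Theorem \ref{classification}:
\begin{enumerate}
\item Tight closure equals plus closure for all homogeneous primary ideals in
all normal standard graded $k$-domains of dimension $d$ if and only if $d=2$
and $k=\Fbar$.
\item All standard graded splinters of dimension $d$ over $k$ are weakly
$F$-regular if and only if either $d=2$, or $d=3$ and $k=\Fbar$.
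\end{enumerate}

The closest earlier work on the geometric side is the following. Bhatt
\cite{bhatt} showed that the higher cohomology of semiample invertible sheaves
is killed by finite covers, and that this fails for sheaves of degree zero on
curves. Langer \cite{langer} used Totaro's nef, non-semiample sheaves over
finite fields \cite{moving} to give first cohomology classes of nef sheaves
which no generically finite cover kills. We start from Totaro's surfaces too,
but we need classes in top degree and we have to allow non-graded extensions of
the cone. Krah and Vial \cite{krahvial} showed that over a finite field the
blow-up of nine points on a smooth cubic is not a splinter. The use of
Artin-Schreier covers for plus closure goes back to Hochster and Huneke
\cite{hhbig} and appears in \cite[Proposition 8.1]{bundles}.

The paper is organized as follows. Section \ref{ideals} turns top cohomology
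classes into primary ideals. Section \ref{cones} compares arbitrary finite
extensions of a cone with finite covers of its base. Section \ref{curves}
studies the preimage of a curve which does not move. Section \ref{splinters}
contains the splinters and section \ref{finite} the three-dimensional example
over a finite field. Section \ref{low} treats the remaining low-dimensional
cases and assembles the classification.

%===========================================================
\section{Top cohomology classes and primary ideals}
\label{ideals}

Throughout, $k$ is a field of characteristic $p>0$ and $q$ is a power of $p$.
Let $X$ be a smooth, projective, geometrically connected variety over $k$ of
dimension $n\geq1$. A \emph{cone} over $X$ is a ring
$R=\bigoplus_{j\geq0}H^0(X,\O_X(j))$, where $\O_X(1)$ is an ample invertible
sheaf for which $R$ is standard graded. All sufficiently divisible powers of an
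ample sheaf have this property. A cone is a normal domain of dimension $n+1$
which is regular outside $\fom=R_+$. We write $\pi:U=D(\fom)\to X$ for the
projection, so that $\pi_*\O_U=\bigoplus_{j\in\ZZ}\O_X(j)$.

A \emph{finite cover} of $X$ is a finite surjective morphism $Y\to X$ with $Y$
integral. A \emph{Galois cover} is the normalization of $X$ in a finite Galois
extension of its function field. Finite extensions $S$ of $R$ are taken to be
domains, and they need not be graded. The preimage of $U$ in $\Spec S$ is
denoted by $U_S$.

\begin{definition}
Let $C\subseteq X$ be a closed subscheme, and let $C_Y\subseteq Y$ and
$C_S\subseteq U_S$ be its scheme-theoretic preimages. Let $\shL$ be an
invertible sheaf on $X$. A class in $H^i(C,\shL|_C)$ \emph{dies on $Y$}
(\emph{dies on $S$}) if its pull back to $C_Y$ (to $C_S$) is zero.
\end{definition}

\begin{remarks}
\label{tools}
We will use the following theorems. In (i) and (ii), $A$ is a finitely generated
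$k$-domain and $A^+$ is its integral closure in an algebraic closure of its
quotient field $Q(A)$.
\begin{enumerate}
\item (Hochster and Huneke \cite{hhbig}.) A sequence of parameters in $A$ is a
regular sequence on $A^+$. In particular $H^i_\fom(R^+)=0$ for a cone $R$ and
$i<\dim R$.
\item (Smith \cite{smith}.) If $I\subseteq A$ is generated by parameters, then
$I^*=I^+$.
\item (Fujita \cite{fujita}.) There is $l_0$ such that $H^i(X,\shN(l))=0$ for
all $i>0$, all $l\geq l_0$ and all nef invertible sheaves $\shN$.
\end{enumerate}
\end{remarks}

The passage from local cohomology to ideals in the next proposition is close in
spirit to \cite{williams} and \cite{lyubezniksmith}.

\begin{proposition}
\label{toideals}
Let $R$ be a cone over $X$ and let $\shL$ be an invertible sheaf such that
$\shL^{-1}$ is not big. Suppose that $\eta\in H^n(X,\shL)$ dies on no finite
extension of $R$. Then there are a homogeneous $\fom$-primary ideal $I$ and a
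homogeneous element $a\in I^*$ with $a\notin I^+$.
\end{proposition}

\begin{proof}
Choose a nonzero section of some $\shL^{-1}(m)$ which has a zero. It identifies
$J=\bigoplus_jH^0(X,\shL(j))$, up to a shift, with a nonzero proper homogeneous
ideal of $R$. On $U$ this ideal is the invertible sheaf $\pi^*\shL$. Hence
$JJ^{-1}$ contains a power of $\fom$, where
$J^{-1}=\{\lambda\in Q(R):\lambda J\subseteq R\}$. Fix $\gamma$ and global
sections $g_1,\dots,g_r$ which generate $\shL(\gamma)$.

Take a homogeneous system of parameters of equal degrees whose first member lies
in $J$, and raise it to a high power. This gives parameters $x_0,\dots,x_n$ of
degree $\delta$ with the following properties:
\begin{itemize}
\item $x_0\in J$ and $x_1\in JJ^{-1}$;
\item $\eta$ is the \v{C}ech class $[a/x_0\cdots x_n]$ for some
$a\in H^0(X,\shL((n+1)\delta))\subseteq J$;
\item $\shL(\delta)$ and $\shL^{-i}(n\delta-(i+1)\gamma)$, $1\leq i\leq n$,
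are nef.
\end{itemize}
Set
$$I=(x_0,\dots,x_n)J+(x_1^2,x_2,\dots,x_n).$$
This ideal contains $x_0^2$, so it is $\fom$-primary.

We first show $a\in I^*$. If sections $h_j$ generate an invertible sheaf $\shB$
and $\shN$ is invertible, then the Koszul complex shows that
\begin{equation}
\label{koszul}
H^0(\shN)=\sum_j h_jH^0(\shN\otimes\shB^{-1})
\quad\text{if}\quad H^i(\shN\otimes\shB^{-i-1})=0\text{ for }1\leq i\leq n.
\end{equation}
Fix $l\geq\max(l_0,0)$ such that $\omega_X^{-1}(l)$ is ample, and fix
$0\neq c\in R_l$. For all $q$ we have $H^n(X,\shL^q(l))=0$. Indeed, otherwise
$\omega_X\otimes\shL^{-q}(-l)$ would have a nonzero section, and $\shL^{-q}$
would be big.

Apply (\ref{koszul}) to $\shN=\shL^q((n+1)q\delta+l)$ and the sections $x_i^q$
of $\shB=\O_X(q\delta)$. The groups to be checked are
$H^i(\shL^q((n-i)q\delta+l))$. They vanish for $i<n$ by Fujita's theorem, and
for $i=n$ by what we have just seen. Thus $ca^q=\sum x_i^qb_i$ with
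$b_i\in H^0(\shL^q(nq\delta+l))$. Now apply (\ref{koszul}) to
$\shN=\shL^q(nq\delta+l)$ and the sections $g_j^q$ of $\shB=\shL(\gamma)^q$.
Here
$$\shN\otimes\shB^{-i-1}=\bigl(\shL^{-i}(n\delta-(i+1)\gamma)\bigr)^q(l),$$
so Fujita's theorem applies again. We get $b_i\in(g_1^q,\dots,g_r^q)R$, and
therefore $ca^q\in I^{[q]}$ for all $q$.

Suppose that $a\in IR^+$. Write $a=a'+b$ with $a'\in(x_0,\dots,x_n)JR^+$ and
$b\in(x_1^2,x_2,\dots,x_n)R^+$. Then $b\in JR^+$. For $\lambda\in J^{-1}$ we
thus have $\lambda b\in R^+$ and
$$x_0\cdot\lambda b=(\lambda x_0)b\in(x_1^2,x_2,\dots,x_n)R^+ .$$
By \ref{tools}(i) it follows that $\lambda b\in(x_1^2,x_2,\dots,x_n)R^+$. Since
$x_1\in JJ^{-1}$, we obtain $x_1b\in(x_1^2,x_2,\dots,x_n)JR^+$. Hence
$$x_1a\in(x_0,x_1^2,x_2,\dots,x_n)JS$$
for some finite extension $S$. On $U_S$ the ideal $JS$ is the pull back of
$\shL$. So $\eta=[x_1a/x_0x_1^2x_2\cdots x_n]$ is a coboundary on $U_S$, which
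is a contradiction.
\end{proof}

\begin{corollary}
\label{notregular}
If a cone $R$ over $X$ is a splinter and $-K_X$ is not big, then $R$ is not
weakly $F$-regular.
\end{corollary}

\begin{proof}
A retraction $S\to R$ shows that a nonzero class in $H^n(X,\omega_X)$ does not
die on $S$. So we may apply \ref{toideals} with $\shL=\omega_X$.
\end{proof}

%===========================================================
\section{Finite extensions of a cone and finite covers of its base}
\label{cones}

A finite cover of $X$ gives a graded finite extension of the cone, but plus
closure allows all finite extensions. For the classes we need, the non-graded
extensions kill nothing more. In this section $k$ is algebraically closed.

\begin{proposition}
\label{nongraded}
Let $R$ be a cone over $X$, let $C\subseteq X$ be a reduced curve and let $\shL$
be an invertible sheaf of degree zero on every component of $C$. Suppose that
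either $C=X$, or $X$ is a surface and $C\cdot C_i=0$ for every component $C_i$
of $C$. If $u\in H^1(C,\shL|_C)$ dies on a finite extension of $R$, then it dies
on a finite cover of $X$.
\end{proposition}

\begin{proof}
Cover $X$ by finitely many affine open sets
$X_\alpha=\Spec B_\alpha\subseteq D_+(x_\alpha)$, $x_\alpha\in R_1$, on which
$\shL$ is trivial and $C$ has an equation $s_\alpha$. (If $C=X$, then
$s_\alpha=0$.) Let $C^{[q]}$ be the subscheme defined by the $s_\alpha^q$. For
$j>0$ the restriction of $\shL^q(-j)$ to $C^{[q]}$ is filtered by invertible
sheaves on $C$ of negative degree on every component. Hence
\begin{equation}
\label{nosections}
H^0(C^{[q]},\shL^q(-j))=0\qquad\text{for all $q$ and all $j>0$}.
\end{equation}

We have $\pi^{-1}(X_\alpha)=\Spec B_\alpha[x_\alpha^{\pm1}]$. The schemes
$\Spec B_\alpha[x_\alpha]$ glue to a line bundle over $X$ whose ring of global
functions is $R$. Let $u$ die on $S$; we may assume that $S$ is normal. Let $Z$
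be the normalization of the line bundle in $Q(S)$, with charts $\Spec A_\alpha$.
Then $S\subseteq A_\alpha$, and $U_S$ is covered by the
$\Spec A_\alpha[x_\alpha^{-1}]$. The ring $A_\alpha$ is normal, and if
$s_\alpha\neq0$, then no prime of height one contains both $s_\alpha$ and
$x_\alpha$. Therefore
\begin{equation}
\label{saturated}
A_\alpha\cap s_\alpha^qA_\alpha[x_\alpha^{-1}]=s_\alpha^qA_\alpha ,
\end{equation}
and the same holds on the overlaps.

Represent $u$ by sections $u_{\alpha\beta}$ of $\shL$ over
$X_\alpha\cap X_\beta$. By assumption there are
$\tau_\alpha\in\shL\otimes A_\alpha[x_\alpha^{-1}]$ with
$\tau_\alpha-\tau_\beta\equiv u_{\alpha\beta}$ modulo $s_\alpha$. We will remove
the poles of the $\tau_\alpha$ along $x_\alpha=0$.

Choose a basis $v_1,\dots,v_r\in S$ of $Q(S)$ over $Q(R)$ and $0\neq c\in R$
with $cS\subseteq\sum Rv_i$. Define $R$-linear maps $\phi_i:S\to R$ by
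$cy=\sum\phi_i(y)v_i$. They localize to $U$ and may be tensored with $\shL^q$.
Take $q$-th powers in the congruence above and apply $\phi_i$. This gives
$$\phi_i(\tau_\alpha^q)-\phi_i(\tau_\beta^q)\equiv
u_{\alpha\beta}^q\,\phi_i(1)\mod s_\alpha^q$$
in $\bigoplus_{j\in\ZZ}\shL^q(j)$. The right hand side has no components of
negative degree, because $\phi_i(1)\in R$. So for $j>0$ the components of degree
$-j$ of the $\phi_i(\tau_\alpha^q)$ glue to a section of $\shL^q(-j)$ on
$C^{[q]}$. This section is zero by (\ref{nosections}). Trivializing $\shL$ on
$X_\alpha$, we conclude that
$\phi_i(\tau_\alpha^q)\in B_\alpha[x_\alpha]+s_\alpha^qB_\alpha[x_\alpha^{\pm1}]$.
Hence
$$c\,\tau_\alpha^q=\sum_i\phi_i(\tau_\alpha^q)v_i\in
A_\alpha+s_\alpha^qA_\alpha[x_\alpha^{-1}]\qquad\text{for all }q.$$

Write $\tau_\alpha=b/x_\alpha^m$ with $b\in A_\alpha$ and $m\geq1$. By
(\ref{saturated}) we get $cb^q\in(x_\alpha^{mq},s_\alpha^q)A_\alpha$ for all
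$q$, so $b\in(x_\alpha^m,s_\alpha)^*$. This ideal is generated by parameters or
is the unit ideal. By \ref{tools}(ii) we may enlarge $S$, for all $\alpha$ at
once, so that $b\in(x_\alpha^m,s_\alpha)A_\alpha$. After changing $\tau_\alpha$
by a multiple of $s_\alpha$ we then have $\tau_\alpha\in\shL\otimes A_\alpha$.
By (\ref{saturated}) the congruences
$\tau_\alpha-\tau_\beta\equiv u_{\alpha\beta}$ now hold on $Z$. So $u$ vanishes
on the preimage of $C$ in $Z$.

Let $Y\subset Z$ be an irreducible component of the preimage of the zero section
which dominates the zero section. Then $Y\to X$ is a finite cover on which $u$
dies.
\end{proof}

\begin{corollary}
\label{boundary}
Let $R$ be a cone over a surface $X$ and let $D\subset X$ be a reduced curve
with $D\cdot D_i=0$ for all components $D_i$. Suppose that $u\in H^1(D,\O_D)$
dies on no finite cover of $X$. Then its image $\eta\in H^2(X,\O_X(-D))$ under
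the connecting homomorphism dies on no finite extension of $R$. Moreover
$I^*\neq I^+$ for some homogeneous $\fom$-primary ideal $I$.
\end{corollary}

\begin{proof}
The sequence $0\to\O_X(-D)\to\O_X\to\O_D\to0$ stays exact on $U_S$. If $\eta$
dies on $S$, then the pull back of $u$ to $D_S$ is the restriction of a class in
$H^1(U_S,\O)=H^2_\fom(S)$. Since $\dim R=3$, this class vanishes in a larger
finite extension by \ref{tools}(i). So $u$ dies on that extension, contrary to
\ref{nongraded}. The divisor $D$ is nef with $D^2=0$, hence not big, and the
last statement follows from \ref{toideals}.
\end{proof}

%===========================================================
\section{Curves which do not move}
\label{curves}

In this section $k$ is algebraically closed and $X$ is a smooth projective
surface.

\begin{definition}
A reduced connected curve $D\subset X$ is \emph{immovable} if $D\cdot D_i=0$ for
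every component $D_i$ of $D$, and only finitely many irreducible curves on $X$
are disjoint from $D$.
\end{definition}

The following lemma rests on a known argument with disjoint divisors and the
Albanese variety; see \cite{totarodivisors} and \cite{bps}.

\begin{lemma}
\label{components}
Let $D$ be immovable and let $Y\to X$ be a finite cover with $Y$ normal. Then
$D_Y$ has at most two connected components. If $k=\Fbar$, then $D_Y$ is
connected.
\end{lemma}

\begin{proof}
Let $\tilde Y\to Y$ be a resolution. Write the pull back of $D$ to $\tilde Y$ as
$E_1+\dots+E_r$, where the $E_i$ are nonzero effective divisors with connected,
pairwise disjoint supports. Then $r$ is the number of connected components of
$D_Y$. By the projection formula $E_i\cdot E_j=0$ for all $i,j$. By the Hodge
index theorem the $E_i$ are numerically proportional.

No morphism from $\tilde Y$ onto a curve contracts any $E_i$. Otherwise its
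fibers have intersection number zero with all $E_j$, so almost all fibers are
disjoint from all $E_j$. Their images in $X$ give infinitely many curves
disjoint from $D$.

Suppose $r\geq2$. Choose $a,b>0$ such that $M=\O(aE_1-bE_2)$ lies in
$\Pic^0(\tilde Y)$. If $M$ had finite order, we would get a morphism onto
$\PP^1$ contracting $E_1$. So $M$ has infinite order, which is impossible for
$k=\Fbar$.

Suppose $r\geq3$. Let $\Gamma$ run through the normalizations of the components
of $E_3$. The kernel of
$\Pic^0(\tilde Y)_{\rm red}\to\prod_\Gamma\Pic^0(\Gamma)$ contains $M$, so it
contains an abelian variety $A\neq0$. The morphism
$\tilde Y\to{\rm Alb}(\tilde Y)\to A^\vee$ is not constant, and it contracts
$E_3$. The pull back $H$ of an ample divisor is nef with $H\cdot E_3=0$. Since
$E_3^2=0$, the Hodge index theorem excludes $H^2>0$. Thus the image of
$\tilde Y$ is a curve, which is a contradiction.
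\end{proof}

For a proper $k$-scheme $T$, the map $y\mapsto y^p-y$ is surjective on
$H^0(T,\O_T)$. So the Artin-Schreier sequence gives an injection
$H^1_\et(T,\ZZ/p)\to H^1(T,\O_T)$, compatible with pull back.

\begin{lemma}
\label{extend}
Let $D\subset X$ be a reduced curve such that $D_Y$ is connected for every
Galois cover $Y\to X$. Let $W\to D$ be a nontrivial $\ZZ/p$-torsor whose class
$u\in H^1(D,\O_D)$ dies on a finite cover of $X$. Then there is a Galois cover
$X'\to X$ with group $\ZZ/p$ which is \'etale over a neighbourhood of $D$ and
restricts to $W$.
\end{lemma}

\begin{proof}
By the injection above, $W$ becomes trivial over $D_Y$ for a finite cover $Y$.
We may take for $Y$ the normalization of $X$ in a normal field extension. A
purely inseparable cover is a universal homeomorphism and does not change
\'etale cohomology. So we may assume that $Y\to X$ is Galois, with group $G$.

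Let $\sigma:D_Y\to W$ be a morphism over $D$. As $D_Y$ is connected, for every
$g\in G$ there is $\chi(g)\in\ZZ/p$ with $\sigma\circ g=\sigma+\chi(g)$. The map
$\chi$ is a homomorphism, and $\chi(g)=0$ whenever $g$ fixes a closed point of
$D_Y$. Hence $G/\ker\chi$ acts freely on the closed points of $X'=Y/\ker\chi$
which lie over $D$. So $X'\to X$ is \'etale over a neighbourhood of $D$.

Put $W'=D_{X'}$. The image of $D_Y\to W'\times_DW$ is closed. It maps
bijectively to $W'$ on closed points, because $\sigma$ is invariant under
$\ker\chi$. Its $p$ translates under $\ZZ/p$ are therefore disjoint and cover
$W'\times_DW$. So the image is also open, and it is the graph of a morphism
$W'\to W$ over $D$. This morphism is equivariant with respect to $\chi$. Since
$W$ has no section, $\chi$ is not zero. Thus $\chi$ is surjective and $W'\to W$
is an isomorphism of torsors.
\end{proof}

%===========================================================
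\section{Splinters which are not $F$-regular}
\label{splinters}

A finite extension $R\subseteq S$ splits if and only if the evaluation map
$\Hom_R(S,R)\to R$ is surjective. This may be checked locally, and it may be
checked after a faithfully flat base change. In particular, a cone $R$ is a
splinter if $R\otimes_k\overline k$ is one.

Let $t\in k$ be transcendental over $\FF_p$. Let $X_t$ be the blow-up of
$\PP^2_k$ in the nine points
\begin{equation}
\label{points}
(0:1:t^j),\quad (t^j:0:1),\quad (1:t^j:0),\qquad j=1,2,3,
\end{equation}
and let $D$ be the strict transform of the triangle $T=\{xyz=0\}$. Then
$D\sim-K_{X_t}$. The curve $D$ is a cycle of three rational curves $D_i$ of self
intersection $-2$, so $D\cdot D_i=0$. In particular $-K_{X_t}$ is nef and not
big.

\begin{lemma}
\label{meets}
If $k$ is algebraically closed, then every curve on $X_t$ meets $D$.
\end{lemma}

\begin{proof}
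The exceptional curves meet $D$. Any other irreducible curve disjoint from $D$
maps to a plane curve $\{G=0\}$, of degree $\nu\geq1$, which meets $T$ only in
the points (\ref{points}). The coefficients $g_x,g_y,g_z$ of
$x^\nu,y^\nu,z^\nu$ in $G$ are then nonzero. We have
$G(0,y,z)=g_z\prod_j(z-t^jy)^{m_j}$ with $\sum m_j=\nu$, so
$g_y/g_z=\pm t^{N_1}$ with $N_1>0$. In the same way $g_z/g_x=\pm t^{N_2}$ and
$g_x/g_y=\pm t^{N_3}$ with $N_2,N_3>0$. Multiplying gives
$t^{N_1+N_2+N_3}=\pm1$, which is impossible.
\end{proof}

\begin{theorem}
\label{ninepoints}
Let $k$ be a field of characteristic $p$ and let $t\in k$ be transcendental over
$\FF_p$. Then every cone $R$ over $X_t$ is a splinter and is not weakly
$F$-regular. Thus $R$ is a three-dimensional normal standard graded domain with
an isolated singularity, in which $I^+=I$ for all ideals but $I^*\neq I$ for
some homogeneous $\fom$-primary ideal.
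\end{theorem}

\begin{proof}
By \ref{notregular} it is enough to show that $R$ is a splinter. For this we may
assume that $k$ is algebraically closed. Write $X=X_t$. By \ref{meets} the curve
$D$ is immovable.

A Galois cover of $X$ which is \'etale over a neighbourhood of $D$ is trivial.
Indeed, by purity its branch locus is a union of curves, so it is empty by
\ref{meets}, and the rational surface $X$ is simply connected.

Let $Y\to X$ be a Galois cover with group $G$. This group permutes the connected
components of $D_Y$ transitively. Suppose there are two of them, and let $H$ be
the common stabilizer. Then $Y/H\to X$ is a Galois cover of degree two whose
involution has no fixed point over $D$. So it is \'etale near $D$, which we have
excluded. By \ref{components}, $D_Y$ is therefore connected.

A cycle of $3p$ rational curves is a nontrivial $\ZZ/p$-torsor over $D$. By
\ref{extend} its class $u\in H^1(D,\O_D)$ dies on no finite cover of $X$. Since
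$\O_X(-D)\cong\omega_X$, Corollary \ref{boundary} yields a class
$\eta\in H^2(X,\omega_X)$ which dies on no finite extension of $R$.

By Serre duality the module
$$E=H^2(U,\pi^*\omega_X)=\bigoplus_{j\in\ZZ}H^2(X,\omega_X(j))$$
is the graded $k$-dual of $R$, that is, the injective hull of $R/\fom$. Its
socle is $H^2(X,\omega_X)=k\eta$. For a finite extension $S$, the \v{C}ech
complex of a homogeneous system of parameters shows that
$E\otimes_RS=H^2(U_S,\pi^*\omega_X)$. Since $\eta$ does not die on $S$, the map
$E\to E\otimes_RS$ is injective. Hence $R_\fom\to S_\fom$ is pure, and being
finite it splits. At all other primes $R$ is regular, so the extension splits
there by Hochster's direct summand theorem in characteristic $p$.
\end{proof}

\begin{remark}
\label{global}
A scheme $X$ is called a splinter if $\O_X\to f_*\O_Y$ splits for every finite
surjective morphism $f:Y\to X$. If a normal standard graded ring $R$ of
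dimension at least two is a splinter, then so is $\Proj R$: split the graded
extension $R\subseteq\bigoplus_{j\geq0}H^0(Y,f^*\O(j))$ and pass to sheaves.
Thus $X_t$ is a smooth projective splinter whose anticanonical divisor is not
big. This disproves a conjecture which is recorded in \cite{krahvial} and
attributed there to \cite{plusregular}.
\end{remark}

We now let $t$ vary. This removes the transcendental element from the ground
field at the cost of one dimension.

\begin{theorem}
\label{family}
Let $k$ be any field of characteristic $p$, for instance $\FF_p$, and let
$d\geq4$. Then there is a $d$-dimensional normal standard graded $k$-domain with
an isolated singularity which is a splinter and is not weakly $F$-regular.
\end{theorem}

\begin{proof}
Let $t$ be the coordinate of $\PP^1$. The points (\ref{points}) define nine
sections of $\PP^2\times\PP^1\to\PP^1$. Blow up the first section, then the
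strict transform of the second, and so on. Every center is a section, hence
smooth. Take the product of the resulting threefold with $\PP^{d-4}$. We obtain
a smooth projective variety $X$ of dimension $d-1$ and a birational morphism
$$\rho:X\to\PP^2\times B,\qquad B=\PP^1\times\PP^{d-4}.$$
The generic fiber of $X\to B$ is the surface $X_t$ over the function field
$k(B)$. In particular $-K_X$ is not big. Choose $\O_X(1)$ so that it defines
both a cone $R$ over $X$ and a cone $R'$ over $X_t$. By \ref{notregular} it
suffices to show that $R$ is a splinter, and we may assume that $k$ is
algebraically closed.

We denote divisors on $\PP^2$ and $B$ and their pull backs by the same letters.
Let $G$ be an effective divisor on $B$. We claim that for some $q=p^e$ there is
a homomorphism
\begin{equation}
\label{psi}
\psi:F^e_*\O_X(G)\to\O_X\quad\text{with}\quad\psi(1)=1 .
\end{equation}
Such a map exists on $B$, since a product of projective spaces is globally
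$F$-regular (see \cite{schwedesmith}). On $\PP^2$ the standard monomial
splitting is a map $F^e_*\O((q-1)T)\to\O$ with $1\mapsto1$. By duality for
Frobenius, the product of these two maps corresponds to a global section of
$$(1-q)(K_{\PP^2\times B}+T)-G .$$
Let $\tilde T\subset X$ be the strict transform of $T\times B$. We have
$K_X+\tilde T=\rho^*(K_{\PP^2\times B}+T)$, because this holds on the generic
fiber and all exceptional divisors dominate $B$. So our section is also a global
section of $(1-q)(K_X+\tilde T)-G$. The same map of function fields therefore
sends $F^e_*\O_X((q-1)\tilde T+G)$ to $\O_X$, and (\ref{psi}) follows.

Tensoring $\psi$ with $\O_X(j)$ gives maps
$F^e_*(\O_X(G)\otimes\O_X(qj))\to\O_X(j)$. Together with the zero map in the
degrees not divisible by $q$, they define a homomorphism
$\psi_U:F^e_*\O_U(G)\to\O_U$ with $\psi_U(1)=1$.

Now let $R\subseteq S$ be a finite extension and let $\shS$ be the corresponding
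sheaf of algebras on $U$. The generic fiber of $U\to B$ is the punctured
spectrum of $R'$. By \ref{ninepoints}, $R'$ is a direct summand of its integral
closure in $Q(S)$. So $\O_U\to\shS$ splits over the generic point of $B$. The
poles of this splitting lie over a divisor of $B$. Hence there are an effective
divisor $G$ on $B$ and a homomorphism $\phi:\shS\to\O_U(G)$ with $\phi(1)=1$.
With $\psi_U$ chosen for this $G$, the map
$$\shS\to\O_U,\qquad y\mapsto\psi_U(\phi(y^q)),$$
is $\O_U$-linear and sends $1$ to $1$. Since $\Gamma(U,\O_U)=R$, it gives a
retraction $S\to R$.
\end{proof}

%===========================================================
\section{Plus closure in dimension three over a finite field}
\label{finite}

The proof of Lemma \ref{meets} needs a transcendental element. Over $\Fbar$ we
start instead from the following theorem of Totaro \cite[Theorem 6.1]{moving}.
For every prime $p$ there are a smooth projective surface $X_0$ over $\Fbar$ and
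a smooth connected curve $C\subset X_0$ with $C^2=0$ such that $\O_{X_0}(C)$ is
not semiample. Some curves may be disjoint from $C$, and we have no control over
the covers branched along them. We avoid this difficulty by passing to a cyclic
cover of $X_0$.

\begin{theorem}
\label{finitefield}
For every prime $p$ there is a three-dimensional normal standard graded domain
$R$ over $\Fbar$, with an isolated singularity, and a homogeneous $R_+$-primary
ideal $I$ with $I^*\neq I^+$. Such an example also exists over a finite field of
characteristic $p$.
\end{theorem}

\begin{proof}
Let $k=\Fbar$. By \ref{boundary}, for the first statement we need a smooth
projective surface $X$, an immovable curve $D\subset X$, and a class in
$H^1(D,\O_D)$ which dies on no finite cover.

\emph{Step 1: the curves disjoint from $C$.}
Let $\Gamma_1,\dots,\Gamma_r$ be distinct irreducible curves disjoint from $C$.
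By the Hodge index theorem their intersection matrix is negative semidefinite.
If a nonzero integral combination $\sum b_i\Gamma_i$ has square zero, then so
does $\Gamma=\sum|b_i|\Gamma_i$. Then $\Gamma$ is numerically proportional to
$C$. Numerically trivial divisors over $\Fbar$ are torsion, so positive
multiples of the disjoint divisors $\Gamma$ and $C$ are linearly equivalent.
This would make $C$ semiample. Hence the matrix is negative definite, and $r$ is
bounded by the Picard number.

So the union $N$ of all curves disjoint from $C$ is a negative definite curve,
possibly empty. Over $\Fbar$, Artin's theorem \cite[Theorem 2.9]{artin}
contracts such a curve. We obtain a birational morphism $X_0\to\overline X$ onto
a normal projective surface, which maps $N$ to a finite set $\Sigma$ and is an
isomorphism elsewhere.

\emph{Step 2: the surface $X$.}
Choose $\ell\in\{2,3\}$ different from $p$. Let $H$ be a very ample divisor on
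$\overline X$ such that $\ell H-C$ is very ample and $H\cdot C\geq2$. Let $s$ be
the section of $\O(C)$ defining $C$. Choose $\gamma\in H^0(\overline X,\O(H))$
with only simple zeros on $C$. For a general
$h'\in H^0(\overline X,\O(\ell H-C))$ put
$$h=\gamma^\ell+sh' .$$
The curve $\Delta_0=\{h=0\}$ avoids $\Sigma$. Away from $C$ it is smooth by
Bertini's theorem. It meets $C$ only at the zeros of $\gamma$, and there
$dh=h'\,ds\neq0$. So $\Delta_0$ is smooth. It is ample on $\overline X$, hence
connected with $\Delta_0^2>0$.

We regard $\Delta_0$ and $H$ as divisors on $X_0$. Let $\rho:X\to X_0$ be the
cyclic cover $z^\ell=h$ in the total space of $\O(H)$, and let $\iota$ generate
its group. The surface $X$ is smooth and connected. The ramification curve
$\Delta$ satisfies $\Delta^2>0$, is fixed pointwise by $\iota$, and lies in
$V=X-\rho^{-1}(N)$.

The curve $D=\rho^*C$ is given over $C$ by $z^\ell=\gamma^\ell$. So it is the
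reduced union of the $\ell$ copies $C_\zeta=\{z=\zeta\gamma\}$ of $C$, where
$\zeta^\ell=1$. All of them meet over each zero of $\gamma$, and they are
disjoint elsewhere. We have $D\cdot C_\zeta=C^2=0$, and every curve disjoint
from $D$ lies in $\rho^{-1}(N)$. Thus $D$ is immovable.

\emph{Step 3: a torsor which is not invariant.}
Let $P\neq P'$ be two of the points where the $C_\zeta$ meet. We may construct
\'etale covers of $D$ by gluing over the components, since the seminormalization
of $D$ is a universal homeomorphism. Define $w_\zeta\in H^1_\et(D,\ZZ/p)$ as
follows. Take the trivial torsor on every component. Glue by the identity at all
intersection points, except that at $P$ the fiber on $C_\zeta$ is shifted by $1$
against the others.

A section of $w_\zeta$ would be constant on each component. These constants
would all agree by the gluing at $P'$, and they would not by the gluing at $P$.
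So $w_\zeta\neq0$. Shifting all fibers at $P$ changes nothing, so
$\sum_\zeta w_\zeta=0$. Finally $\iota$ permutes the $w_\zeta$ cyclically. If
$w=w_1$ were invariant, we would get $\ell w=0$, which is false. Hence
$\iota^*w\neq w$.

\emph{Step 4: the class of $w$ dies on no finite cover.}
Suppose that it does. By \ref{components} and \ref{extend}, $w$ is induced by a
Galois cover of $X$ with group $\ZZ/p$ which is \'etale near $D$. By purity this
cover is \'etale over $V$. So $w$ is the restriction of a class
$\tilde w\in H^1_\et(V,\ZZ/p)$.

The class $\tilde w-\iota^*\tilde w$ is nonzero on $D$, so it defines a
connected \'etale cover $V'\to V$ of degree $p$. It is zero on $\Delta$, because
$\iota$ is the identity there. Thus $V'$ contains $p\geq2$ disjoint complete
curves of self intersection $\Delta^2>0$. This contradicts the Hodge index
theorem on a smooth projective compactification of $V'$.

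This proves the first statement. For the second, the ring $R$, the ideal $I$, an
element $a\in I^*-I^+$ and a multiplier $c$ for $a$ are all defined over some
finite field $k'$, say $R=R'\otimes_{k'}\Fbar$ and $I=I'R$. The relations
$ca^q\in I^{[q]}$ descend to $R'$ by faithful flatness. Since $R$ is integral
over $R'$, we have $R^+=(R')^+$. Hence $a\in(I')^*$ and $a\notin(I')^+$.
\end{proof}

%===========================================================
\section{Low dimensions and the classification}
\label{low}

Two cases are left. The first is essentially known. For $p=2$ there is the
example of \cite{brennermonsky}, and Bhatt \cite{bhatt} observed that the first
cohomology of a degree zero sheaf on a curve need not be killed by finite
covers. We give a short proof which covers all the fields we need.

\begin{proposition}
\label{dimensiontwo}
Let $k\neq\Fbar$ be algebraically closed of characteristic $p$. Then there is a
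smooth projective curve $X$ over $k$ such that every cone over $X$ contains a
homogeneous $\fom$-primary ideal $I$ with $I^*\neq I^+$.
\end{proposition}

\begin{proof}
Let $X_0$ be an ordinary curve of genus two over $\Fbar$ (see \cite{koblitz}),
and let $X$ be its base change to $k$. Choose $P_0\in X_0(\Fbar)$ and a point
$P\in X_0(k)$ which maps to the generic point of $X_0$. Then $\shL=\O_X(P-P_0)$
has infinite order, since torsion points of the Jacobian are defined over
$\Fbar$. By Riemann-Roch there is $0\neq u\in H^1(X,\shL)$.

Let $\shB=F_*\O_X/\O_X$, which comes from $X_0$. Ordinarity means that
$H^0(\shB)=0$. For fixed $q$, the function $Q\mapsto h^0(\shB(qQ-qP_0))$ on
$X_0$ is upper semicontinuous and vanishes at $P_0$. So it vanishes at the
generic point, and $H^0(\shB\otimes\shL^q)=0$. The exact sequences
$$0\to\shL^q\to F_*\shL^{pq}\to\shB\otimes\shL^q\to0$$
now show that no power of Frobenius kills $u$.

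Suppose that $u$ dies on a finite cover $Y$. We may assume that $Y$ is the
normalization of $X$ in a normal field extension with automorphism group $G$.
The pull back of $\shL$ to $Y$ is nontrivial of degree zero, so it has no
nonzero sections. Hence the $0$-cochain on $Y$ whose coboundary is a given
cocycle for $u$ is unique, and thus $G$-invariant. So $u$ dies on $Y/G$. But
$Y/G\to X$ is purely inseparable, hence isomorphic to a power of Frobenius, and
this is a contradiction. The result follows from \ref{nongraded} and
\ref{toideals}.
\end{proof}

The second case shows that the transcendental element in \ref{ninepoints} cannot
be avoided. A normal variety $X$ over an algebraically closed field is
\emph{globally $F$-regular} if for every effective divisor $G$ some map
$\O_X\to F^e_*\O_X(G)$ splits. We need the following results.
\begin{itemize}
\item A connected proper splinter of positive dimension over a field of
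characteristic $p$ has no nonzero pluricanonical forms
\cite[Theorem 9.1]{krahvial}.
\item A normal projective surface $X$ over $\Fbar$ is $\QQ$-factorial. If
$\Theta$ is an effective $\QQ$-divisor and $K_X+\Theta$ is nef, then
$K_X+\Theta$ is semiample \cite{tanaka}.
\item If $\O_X\to F_*\O_X(G)$ splits for an effective divisor $G$ whose
complement is affine and strongly $F$-regular, then $X$ is globally $F$-regular.
Section rings of ample sheaves on globally $F$-regular projective varieties are
strongly $F$-regular \cite[Theorem 3.9 and Proposition 5.3]{schwedesmith}.
\item A $\QQ$-Gorenstein splinter of finite type over a perfect field is weakly
$F$-regular \cite{singh}, and in dimension two it is then strongly $F$-regular
\cite{williams}.
\end{itemize}

\begin{proposition}
\label{positive}
Let $R$ be a standard graded splinter over an algebraically closed field $k$ of
characteristic $p$. Suppose that $\dim R=2$, or that $\dim R=3$ and $k=\Fbar$.
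Then $R$ is strongly $F$-regular.
\end{proposition}

\begin{proof}
The ring $R$ is normal, and $X=\Proj R$ is a splinter by \ref{global}. It
suffices to show that $X$ is globally $F$-regular. If $X$ is a curve, then it is
$\PP^1$ and we are done. So let $X$ be a surface over $\Fbar$.

A splitting of Frobenius gives an effective $\QQ$-divisor $\Theta\sim_\QQ-K_X$.
Let $\Theta=P+N$ be its Zariski decomposition. The nef part $P$ is effective and
$P\sim_\QQ K_X+\Theta+P$, so $P$ is semiample. If $P$ is big, let $g:X\to X_1$
be the birational morphism defined by $P$. Otherwise let $g$ be the contraction
of the support of $N$ \cite{artin}. In both cases $g$ contracts $N$, we have
$$K_X+N=g^*K_{X_1},$$
and $-K_{X_1}\sim_\QQ g_*P$ is semiample. The surface $X_1$ is a splinter, and
so are its open subsets and the generic fibers of its fibrations. To see this,
normalize $X$ in the function field of a given cover, and push forward and
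restrict the splitting.

If $P$ is not big, the generic fiber of the fibration defined by $-K_{X_1}$ is a
proper splinter of positive dimension with torsion canonical class. This is
impossible. So $P$ is big and $-K_{X_1}$ is ample. A splitting of Frobenius on
$X_1$ corresponds to an effective divisor $G\sim(1-p)K_{X_1}$ for which
$\O_{X_1}\to F_*\O_{X_1}(G)$ splits. The complement of $G$ is an affine
$\QQ$-Gorenstein splinter, hence strongly $F$-regular. Therefore $X_1$ is
globally $F$-regular.

Every effective divisor on $X$ is bounded above by $g^*G_1$ for an effective
Cartier divisor $G_1$ on $X_1$. A splitting of $\O_{X_1}\to F^e_*\O_{X_1}(G_1)$
is a section of $(1-q)K_{X_1}-G_1$, where $q=p^e$. Since $N\geq0$ and
$$(1-q)K_X-g^*G_1=g^*\bigl((1-q)K_{X_1}-G_1\bigr)+(q-1)N,$$
it also splits $\O_X\to F^e_*\O_X(g^*G_1)$. So $X$ is globally $F$-regular.
\end{proof}

\begin{theorem}
\label{classification}
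Let $k$ be an algebraically closed field of characteristic $p>0$ and let
$d\geq2$. Then the following hold.
\begin{enumerate}
\item We have $I^*=I^+$ for all homogeneous $R_+$-primary ideals $I$ in all
normal standard graded $k$-domains $R$ of dimension $d$ if and only if $d=2$ and
$k=\Fbar$.
\item All standard graded splinters of dimension $d$ over $k$ are weakly
$F$-regular if and only if either $d=2$, or $d=3$ and $k=\Fbar$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i). Equality for $d=2$ and $k=\Fbar$ is Brenner's theorem \cite{dimtwo}.
Proposition \ref{dimensiontwo} gives a counterexample for $d=2$ and
$k\neq\Fbar$, and Theorem \ref{finitefield} gives one for $d=3$ and $k=\Fbar$.
To raise the dimension, let $a\in I^*-I^+$ in $R$ and consider the ideal $(I,x)$
of $R[x]$. Clearly $a\in(I,x)^*$. If $a\in(I,x)S$ for a finite extension $S$ of
$R[x]$, then reducing $S$ modulo a prime lying over $(x)$ gives $a\in I^+$, a
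contradiction.

(ii). This follows from \ref{positive}, \ref{ninepoints} and \ref{family}.
\end{proof}

\begin{remark}
The positive statements in \ref{classification} use the grading. We do not know
whether $I^*=I^+$ holds for all ideals in two-dimensional domains of finite type
over a finite field, nor whether all three-dimensional splinters of finite type
over a finite field are $F$-regular. Our examples do not bear on the question
whether weakly $F$-regular rings are strongly $F$-regular.
\end{remark}

%===========================================================
\end{document}
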